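\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\epsilon}
\newcommand{\define}[1]{\textbf{#1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[A genus-independent model]{A genus-independent model for hyperbolic $3$--manifolds fibering over the circle}
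\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, after passing to a cyclic cover, a closed fibered hyperbolic $3$--manifold is almost isometric on most of its volume to a chain of quasi-Fuchsian blocks read off from its veering triangulation. The constants depend neither on the manifold nor on the genus of the fiber. The main step is that convex core volume is almost additive along the veering triangulation. It also follows that hyperbolic volume is approximated by a universal local formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented hyperbolic $3$-manifold that fibers over the circle, with fiber $S$ and monodromy $\phi$. By work of Minsky \cite{Mi} and Brock--Canary--Minsky \cite{BCM}, the invariant laminations of $\phi$ determine a combinatorial model that is bilipschitz to the infinite cyclic cover of $M$. The bilipschitz constant depends on the genus of $S$.

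As Minsky and Taylor emphasize in \cite{MT2}, this dependence is a basic obstacle to using the model. A single manifold can have fibers of unbounded genus, and the virtual fibering theorem gives no control on the genus. They respond by bounding the input of the model, the subsurface projections, uniformly over all fibers of $M$. This leaves the question that motivates their work. Can the hyperbolic metric itself be described from the laminations, with constants that do not depend on the genus?

We give such a description. It is valid on all but a small proportion of the volume, and there its bilipschitz constant is close to $1$.

\subsection*{Main results}
The laminations of $\phi$ determine a partially ordered family of triangulations of $S$, the \emph{sections} of the veering triangulation (Section~\ref{sec:sections}). One moves up in this order by flipping edges, or dually by splitting train tracks. For a section $T$, let $X_T$ be the closed Riemann surface obtained by making every triangle of $T$ equilateral. For two sections, the \define{block} $B(T,T')$ is the closed unit neighborhood of the convex core of the quasi-Fuchsian manifold $Q(X_T,X_{T'})$, and $V(T,T')$ is its volume. A block depends only on the finite sequence of flips from $T$ to $T'$.

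A \define{chain} for $M$ is a sequence of sections $T_0\le T_1\le\dots\le T_k=\phi^{-1}(T_0)$. Its \define{model} $\cM$ is formed by arranging the blocks $B(T_{i-1},T_i)$ in a circle and joining consecutive ones by the collars $X_{T_i}\times[0,1]$.

\begin{theorem}[Uniform model]\label{th:model}
For all $\ep,R>0$ there is a constant $K$, depending only on $\ep$ and $R$, with the following property. Let $M$ be a closed fibered hyperbolic $3$-manifold with fiber $S$ and $\vol(M)\ge K|\chi(S)|$. Then there are a chain whose blocks each have volume at most $K|\chi(S)|$, a homotopy equivalence $F\colon\cM\to M$ from its model, and an open subset $U$ of the blocks, such that:
\begin{enumerate}
\item $F|_U$ is a smooth embedding with $(1+\ep)$-bilipschitz derivative;
\item the set $U_R$ of points whose $R$-neighborhood lies in $U$ satisfies
\[
\vol(U_R)\ge(1-\ep)\vol(\cM)\quad\text{and}\quad\vol(F(U_R))\ge(1-\ep)\vol(M).
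\]
\end{enumerate}
\end{theorem}

The hypothesis on $\vol(M)$ can always be met by replacing $\phi$ with a power, which changes neither the fiber nor the infinite cyclic cover. Nothing is assumed about the genus, the injectivity radius, or the subsurface projections. Theorem~\ref{th:quant} gives an error estimate for an arbitrary chain.

The heart of the proof is our second result. It says that a flip sequence never loses a significant part of the volume that it has created.

\begin{theorem}[Additivity of volume]\label{th:add}
There is a universal constant $C$ such that for any sections $T_0\le\dots\le T_k$, the sum $\Sigma=\sum_{i=1}^kV(T_{i-1},T_i)$ satisfies
\[
|V(T_0,T_k)-\Sigma|\le Ck|\chi(S)|\log\Big(2+\frac{\Sigma}{k|\chi(S)|}\Big).
\]
If the sections form a chain for $M$, the same bound holds for $|\vol(M)-\Sigma|$.
\end{theorem}

So if the average block has volume $K|\chi(S)|$, the blocks compute $\vol(M)$ with relative error $O(\log K/K)$, in every genus. In particular, if the flip sequence of $M$ is the concatenation of those of two fibered manifolds $M_1$ and $M_2$, then
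\[
|\vol(M)-\vol(M_1)-\vol(M_2)|\le C|\chi(S)|\log\big(2+\vol(M)/|\chi(S)|\big).
\]

These theorems localize the geometry in the direction of the flow. For volume we can also localize along the fiber. A \define{sweep} of length $L$ is a sequence of sections $(T_j)_{j\in\mathbb Z}$ with $T_{j+L}=\phi^{-1}(T_j)$, in which $T_{j+1}$ comes from $T_j$ by one round of simultaneous upward flips. The \emph{$r$-pattern} $\pi_r(e,j)$ of an edge $e$ of $T_j$ records the triangles and flips within $r$ steps of $e$ in the universal cover (Section~\ref{sec:local}). For each $r$ there are finitely many possible patterns.

\begin{theorem}[Volume is local]\label{th:local}
For every $\ep>0$ there are an integer $r$ and a real function $\psi$ on the set of $r$-patterns such that, for every closed fibered hyperbolic $3$-manifold $M$ with fiber $S$ and every sweep of length $L$,
\[
\Big|\vol(M)-\sum_{j=1}^L\sum_{e\in T_j}\psi(\pi_r(e,j))\Big|\le\ep L|\chi(S)|.
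\]
\end{theorem}

Three limitations should be noted. We treat only closed fibers. Theorem~\ref{th:model} says nothing about the exceptional set, so it does not estimate the length of an individual geodesic as the model of \cite{BCM} does. Finally, we do not know if the logarithm in Theorem~\ref{th:add} is needed.

\subsection*{Relation to previous work}
The veering triangulation is due to Agol \cite{Ag}. We use Gu\'eritaud's description of it \cite{Gu} and the order on sections from \cite{MT1,MT2}.

In fixed genus, models assembled from quasi-Fuchsian pieces are familiar \cite{BMNS,Vi1}, as is the inflexibility of deep regions of convex cores \cite{Mc,BB1}. The constants there depend on the surface. The same is true of Brock's two-sided volume estimates \cite{Br} and of Viaggi's effective length bounds \cite{Vi2}. Explicit \emph{upper} bounds for $\vol(M)$ in all genera were found by Kojima--McShane \cite{KM} and Brock--Bromberg \cite{BB2}, and recently improved by Rudd \cite{Ru}. The closest result to Theorem~\ref{th:add} is also in \cite{KM,BB2}: the core volume of $Q(\phi^{-m}X,\phi^mX)$ differs from $2m\vol(M)$ by a constant depending on $\phi$ and $X$. The case $k=1$ of Theorem~\ref{th:add} gives, for a suitable $X$, an error term that is universal.

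Our proof adapts several known ideas. We express renormalized volume as a determinant on $L^2$-cohomology. This is an equivariant version of computations of Schiffer \cite{Sf} and Takhtajan--Teo \cite{TT}, and is in the spirit of the L\"uck--Schick theorem \cite{LS}. We then use the veering structure to split an $L^2$-class into a part that stays small in the past and a part that stays small in the future. This splitting, Proposition~\ref{prop:split}, is the main new ingredient. It is built from quasi-cocycles of Brooks type \cite{Bk,BBF}, and its last step borrows a device from the vanishing theorems for cup products in bounded cohomology \cite{BM}. Finally, the natural map of Besson--Courtois--Gallot \cite{BCG} turns the volume estimate into a metric one.

\subsection*{Summary of paper}
Section~\ref{sec:background} collects the results that we quote. Section~\ref{sec:quasi} constructs the quasi-cocycles of a section, and is the only place where flat geometry is used. Section~\ref{sec:det} reduces additivity of volume to a splitting statement, which is proved in Section~\ref{sec:split}. Theorems~\ref{th:add}, \ref{th:model} and~\ref{th:local} are proved in Sections~\ref{sec:add}, \ref{sec:model} and~\ref{sec:local}, respectively.

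\section{Background}\label{sec:background}

Throughout, $S$ is a closed oriented surface of genus at least $2$, $G=\pi_1(S)$, and $n=|\chi(S)|$. A tilde denotes a universal cover. The letter $C$, whose value may change from line to line, and the constants implicit in $O(\cdot)$ are \emph{universal}.

\subsection{Sections of the veering triangulation}\label{sec:sections}
Give $S$ the singular flat structure of $\phi$. All cone angles are at least $3\pi$, and no saddle connection is horizontal or vertical. Let $\cV$ be the set of singularities of the CAT(0) plane $\wt S$.

A \define{$\tau$-edge} is a saddle connection whose lifts are diagonals of rectangles with horizontal and vertical sides and no singularities inside. If two $\tau$-edges cross in $\wt S$, then the rectangle of the steeper one, $e'$, passes through that of the other, $e$, from top to bottom. We write $e<e'$. In flat coordinates the range of heights of $e$ is then contained in that of $e'$, and the horizontal range of $e'$ is contained in that of $e$.

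A \define{section} is a triangulation of $S$ by $\tau$-edges, with the singularities as vertices. It has at most $6n$ triangles and $9n$ edges. We write $T\le T'$ if $e<e'$ whenever an edge $e$ of $T$ crosses an edge $e'$ of $T'$. This is a partial order, and $T\le T'$ implies that $T'$ is reached from $T$ by finitely many upward flips. There is a section with $T\le\phi^{-1}(T)$. See \cite[Section 3.1]{MT2} for these facts. In particular, chains and sweeps exist.

\subsection{Quasi-Fuchsian manifolds}
For marked Riemann surfaces $X$ and $Z$, let $Q(X,Z)=\HH^3/G$ be the quasi-Fuchsian manifold, with domains of discontinuity $\Omega_X$ and $\Omega_Z$. Its limit set has measure zero. Let $B(X,Z)$ be the closed unit neighborhood of its convex core, and let $V(X,Z)=\vol B(X,Z)$. We need three facts.

\begin{enumerate}
\item[(Q1)] The rays orthogonal to the convex core identify its complement with $(X\sqcup Z)\times(0,\infty)$, the second coordinate $\rho$ being distance to the core. The metric lies between $d\rho^2+\sinh^2\!\rho\,ds^2$ and $d\rho^2+4\cosh^2\!\rho\,ds^2$, where $ds$ is the Poincar\'e metric. This combines the description of equidistant surfaces in \cite{EM} with the fact that Thurston's projective metric lies between $ds$ and $2\,ds$ \cite[Section 2]{BBB}.

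\item[(Q2)] The renormalized volume $V_R(X,Z)$ is smooth, vanishes when $X=Z$, and differs from the volume of the core, hence from $V(X,Z)$, by $O(n)$. Its derivative in the direction of a Beltrami differential $\mu$ on $Z$ is $-\re\int_Z\mu\,\mathcal Sf\,dx\,dy$, where $\mathcal Sf$ is the Schwarzian derivative of a Riemann map $f\colon\Omega_Z\to\mathbb D$ \cite{KS,Sc,BBB}.

\item[(Q3)] For every $X$, $V(X,\phi^{-2m}X)/2m\to\vol(M)$ as $m\to\infty$ \cite{BB2,KM}.
\end{enumerate}

By (Q1), $\partial B(X,Z)$ is uniformly bilipschitz to $X\sqcup Z$. Collars are always attached by this identification, and carry the product of the Poincar\'e metric with $[0,1]$.

\subsection{Hilbert modules}
We use Hilbert $G$-modules, with their von Neumann trace $\tr$ and dimension; see \cite{Lu2,FK}. A \emph{submodule} is a closed invariant subspace, and an \emph{operator} is a bounded equivariant linear map. Set $\|A\|_1=\tr|A|$ and $\|A\|_2^2=\tr A^*A=\|A^*\|_2^2$. If $A$ takes values in $L^2$ forms on a space with a free proper $G$-action, then $\|A\|_2^2$ is the integral over the quotient of the squared Hilbert--Schmidt norm of $w\mapsto(Aw)(y)$.

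\begin{enumerate}
\item[(H1)] For $s>0$ and $p=1,2$, an operator $A$ has norm at most $s^{-1/p}\|A\|_p$ on a submodule of codimension at most $s$. Codimension is subadditive under intersections, and does not increase under taking preimages.

\item[(H2)] Let $A\ge0$ act on a module of dimension $n$. Suppose that for each $s\in(0,n]$ we have $\langle Aw,w\rangle\le b(s)\|w\|^2$ on a submodule of codimension at most $s$. Then $\tr\log(1+A)\le\int_0^n\log(1+b(s))\,ds$.

\item[(H3)] For an invertible operator on a module of finite dimension, let $\ld A=\tr\log|A|$ be the logarithm of the Fuglede--Kadison determinant. It does not depend on the invariant inner product, and $\ld(AA')=\ld A+\ld A'$. On positive operators it is monotone, with derivative $\tr(A^{-1}\dot A)$. For fixed $D\ge0$, the difference
\[
\ld(A+D)-\ld A=\ld(1+D^{1/2}A^{-1}D^{1/2})
\]
decreases as the positive operator $A$ increases.
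\end{enumerate}

Let $\cH$ be the space of closed real $L^2$ one-forms on $\wt S$, modulo the closure of the differentials of compactly supported functions. It has dimension $n$, and carries the pairing $\omega(w,w')=\int_{\wt S}w\wedge w'$. A marked Riemann surface $X$ gives a norm $\|w\|_X$, the least $L^2$ norm of a representative of $w$ on $\wt X$. It is attained by the harmonic representative. The Hodge star $J_X$ is an isometry of this norm, and $\omega(w,J_Xw')=\langle w,w'\rangle_X$. Thus each norm $\|\cdot\|_X$ is self-dual with respect to $\omega$.

\section{Veering triangulations and quasi-cocycles}\label{sec:quasi}

In this section we fix a section $T$ and divide paths in $\wt S$ into two parts. One part vanishes on edges below $T$ and the other is bounded on edges above $T$. Both are additive up to a universal error.

Every triangle of $T$ has one \emph{horizontal corner}, which contains a horizontal direction, and one \emph{vertical corner}. These are different, since otherwise their vertex would lie inside the rectangle spanned by the opposite side. The third corner is \emph{neutral}.

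Join the center of each triangle of $\wt T$ to the midpoints of its sides by \emph{spokes}, and to its vertices by \emph{corner arcs}. The two spokes that end on the sides of the neutral corner are called neutral. A \define{letter} is a corner arc or a spoke that is not neutral. Let $\cE$ be the set of letters, oriented equivariantly. Collapsing the neutral spokes in the union of all spokes and corner arcs gives a graph $\Gamma$ with edge set $\cE$, whose vertex set contains $\cV$.

For a function $\eta$ of pairs, write $\delta\eta(x,y,z)=\eta(y,z)-\eta(x,z)+\eta(x,y)$. We write $|\cdot|$ for the $\ell^1$ norm on the space $\R[\cE]$ of $1$-chains of $\Gamma$.

\begin{proposition}[Quasi-cocycles of a section]\label{prop:quasi}
There are antisymmetric equivariant maps $\eta^\pm\colon\cV^2\to\R[\cE]$ such that:
\begin{enumerate}
\item $\eta^+(x,y)+\eta^-(x,y)$ has boundary $y-x$;
\item $|\delta\eta^\pm(x,y,z)|\le C$ for all $x,y,z\in\cV$;
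\item $\eta^+$ vanishes on the edges of any section $T_-\le T$, and $|\eta^-|\le C$ on the edges of any section $T_+\ge T$;
\item if $x,y,z$ span a triangle of some section, then each letter of $\delta(\eta^++\eta^-)(x,y,z)$ lies in a triangle of $\wt T$ that has $x$, $y$ or $z$ as a vertex.
\end{enumerate}
\end{proposition}

\subsection{The punctured surface}
Let $\wh S$ be the metric completion of the universal cover of $\wt S\smallsetminus\cV$. It is a CAT(0) space triangulated by the lift of $T$, and the dual graph of this triangulation is a tree. The triangles at a vertex $x$ form a line $\ell_x$ in the tree.

Given triangles $F,F'$ of $\wh S$, follow the spokes along the tree from the center of $F$ to that of $F'$, and project the path to a chain in $\Gamma$. In each intermediate triangle the path cuts off a corner. It picks up one letter if this corner is horizontal or vertical, and none if it is neutral. Let $\zeta^+(F,F')$ be the signed sum of the letters picked up at horizontal corners, and let $\zeta^-(F,F')$ be the rest of the chain. For three triangles, all contributions cancel except those in the median triangle. Hence
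\begin{equation}\label{eq:zeta}
|\delta\zeta^\pm|\le C,\qquad\delta(\zeta^++\zeta^-)=0.
\end{equation}

For distinct vertices $x,y$ of $\wh S$, choose $F\in\ell_x$ and $F'\in\ell_y$ as close as possible in the tree, and set
\[
\wh\eta^+(x,y)=\zeta^+(F,F'),\qquad\wh\eta^-(x,y)=[x,F]+\zeta^-(F,F')+[F',y],
\]
where brackets denote corner arcs. The choice is unique unless $xy$ is an edge. In that case there are two choices, both with $F=F'$, and we take the average.

\begin{lemma}[Polygons]\label{lem:polygon}
Let $x_1,\dots,x_k$ be a cyclic sequence of vertices of $\wh S$, consecutive ones being distinct. If the geodesics from $x_i$ to $x_{i-1}$ and $x_{i+1}$ make an angle at most $2\pi$ in the link of $x_i$, for every $i$, then $|\sum_i\wh\eta^\pm(x_i,x_{i+1})|\le Ck$.
\end{lemma}

\begin{proof}
The triangle $F$ in the definition contains an initial segment of the geodesic $[x,y]$. This is clear if $xy$ is an edge. Otherwise the side of $F$ opposite $x$ separates $x$ from $y$, and so meets $[x,y]$.

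At $x_i$ we therefore have two triangles in $\ell_{x_i}$, containing directions at most $2\pi$ apart. The path between them cuts off only corners at $x_i$, and boundedly many of these are horizontal or vertical. So $\zeta^\pm$ is bounded on this pair. After adding these $k$ terms and discarding corner arcs, our sum is the sum of $\zeta^\pm$ around a cycle of $2k$ triangles. Now apply \eqref{eq:zeta}.
\end{proof}

\subsection{Filling in the singularities}
Suppose a geodesic $[x,y]$ of $\wt S$, with $x,y\in\cV$, passes through a singularity $v$. Each side makes an angle at least $\pi$ at $v$, so it contains at least two horizontal or vertical directions. Call $v$ \emph{straight} if one side contains exactly two. That side has angle less than $3\pi/2$, and it is unique because there are at least six such directions at $v$.

Cut $[x,y]$ into \emph{pieces} at the singularities that are not straight. Lift each piece to $\wh S$ by passing each straight singularity on its distinguished side. The lift is a local geodesic, and hence a geodesic. Define $\eta^\pm(x,y)$ to be the sum of the values of $\wh\eta^\pm$ on the lifted pieces, and put $\eta^\pm(x,x)=0$.

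\begin{proof}[Proof of Proposition~\ref{prop:quasi}]
Antisymmetry, equivariance and (1) hold by construction.

For (2), first note that for any singularity $v$ on $[x,y]$,
\begin{equation}\label{eq:cut}
|\eta^\pm(x,y)-\eta^\pm(x,v)-\eta^\pm(v,y)|\le C.
\end{equation}
The left side vanishes unless $v$ is straight. If $v$ is straight, apply Lemma~\ref{lem:polygon} to $v$ and the two ends of its piece.

Two geodesics from the same point meet in a common initial segment, and they can branch only at singularities. So either the three sides of the triangle $xyz$ share a singularity, in which case \eqref{eq:cut} proves (2), or deleting the common segments leaves a geodesic triangle that is a Jordan curve. By \eqref{eq:cut} we may assume that $xyz$ itself bounds a disk. Let $\theta_v$ be the angle of this disk at $v$. The Gauss--Bonnet formula reads
\[
\sum_{v\text{ inside}}(\theta_v-2\pi)+\sum_{v\text{ on an open side}}(\theta_v-\pi)+\theta_x+\theta_y+\theta_z=\pi.
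\]
All terms are nonnegative and the last three are positive. So there is no singularity inside, and the disk lifts to $\wh S$. Also, the tangent line of each side turns monotonically through a total angle less than $\pi$. A singularity on an open side is straight, with the disk on its distinguished side, unless the tangent line turns through a horizontal or vertical direction there. There are at most two such exceptions on each side. Cut the sides at the exceptions, using \eqref{eq:cut}. The boundary of the lifted disk now consists of at most nine lifted pieces, meeting at angles less than $2\pi$. Lemma~\ref{lem:polygon} gives (2).

For (3), let $e$ be an edge of $\wt T_-$. It is a single piece, and the claim is clear if $e$ belongs to $\wt T$. Otherwise its path in the tree crosses exactly the edges that $e$ crosses. If $e$ cuts off a corner with sides $f$ and $f'$, then $e<f$ and $e<f'$. So the range of heights of $e$ lies in those of both $f$ and $f'$. At a horizontal corner these two ranges have only one point in common, so the corner is not horizontal. Thus $\eta^+(e)=0$. In the same way an edge of $\wt T_+$ cuts off no vertical corner, so $\eta^-$ consists only of letters in the first and last triangles.

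For (4), lift the triangle to $\wh S$. The three tree paths of its sides can be closed up by segments of $\ell_x$, $\ell_y$ and $\ell_z$, and a closed path in a tree is zero as a chain. So $\delta(\eta^++\eta^-)(x,y,z)$ consists of these segments and of corner arcs at $x,y,z$.
\end{proof}

\section{From volumes to determinants}\label{sec:det}

Here we translate inequalities between volumes into linear algebra on $\cH$. No triangulations are involved. Fix a marked Riemann surface $Y$, use $\langle\cdot,\cdot\rangle_Y$ as the inner product on $\cH$, and write $J=J_Y$. For any $X$, define a positive invertible operator $A_X$ by $\|w\|_X^2=\langle A_Xw,w\rangle_Y$. Self-duality of $\|\cdot\|_X$ says that
\begin{equation}\label{eq:dual}
A_X=J^{-1}A_X^{-1}J,\qquad\text{and hence}\qquad\ld A_X=0.
\end{equation}

\begin{lemma}\label{lem:det}
For all $X$ and $Z$ we have $V_R(X,Z)=3\pi\ld\big(\tfrac12(A_X+A_Z)\big)$. In particular, $V(X,Z)=3\pi\ld(A_X+A_Z)+O(n)$.
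\end{lemma}

\begin{proof}
Both sides vanish when $Z=X$, so it is enough to compare their derivatives in $Z$.

Let $\cD$ be the space of real functions of finite Dirichlet energy on $\wh{\mathbb C}$, modulo constants. Let $\cD_0(\Omega)\subset\cD$ be the closure of $C_c^\infty(\Omega)$, and decompose orthogonally
\[
\cD=\cD_0(\Omega_X)\oplus\cD_0(\Omega_Z)\oplus\cD'.
\]
For $u\in\cD$, the restrictions of $du$ to $\Omega_X$ and $\Omega_Z$ define the same class in $\cH$, and this identifies $\cH$ with the quotient of $\cD$ by the first two summands. For a Fuchsian group this follows by reflection in the circle. It follows in general because a quasiconformal conjugacy preserves all the spaces in the statement. Functions in $\cD'$ are harmonic on both domains, so $\cD'$ is $\cH$ with the quadratic form $\|\cdot\|_X^2+\|\cdot\|_Z^2$.

Deform $Z$ by the Beltrami differential $t\mu$. The energy of a function $u$ on $\Omega_Z$ becomes $4\int|u_{\bar z}-t\mu u_z|^2/(1-t^2|\mu|^2)$. Minimizing over a class, we see that $A_Z$ is differentiable in norm, and that $\langle\dot A_Zw,w\rangle_Y=-8\re\int_{\Omega_Z}\mu u_z^2$, where $u\in\cD'$ represents $w$. So for an orthonormal basis $(u_k)$ of $\cD'$,
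\[
\tr\big((A_X+A_Z)^{-1}\dot A_Z\big)=-8\re\int_Z\mu\sum_k(\partial_zu_k)^2.
\]
The reproducing kernel of $\cD$ is $-\frac1{2\pi}\log|z-\zeta|$, up to functions of one variable. That of $\cD_0(\Omega_Z)$ is the Green's function. Up to functions of one variable, the kernel of $\cD'$ on $\Omega_Z$ is therefore
\[
\frac1{2\pi}\log\Big|\frac{f(z)-f(\zeta)}{z-\zeta}\Big|-\frac1{2\pi}\log\big|1-f(z)\overline{f(\zeta)}\big|,
\]
with $f$ as in (Q2). Applying $\partial_z\partial_\zeta$ and letting $\zeta\to z$ gives $\sum_k(\partial_zu_k)^2=\mathcal Sf/24\pi$. So the derivative of $3\pi\ld(A_X+A_Z)$ is $-\re\int_Z\mu\,\mathcal Sf$, which agrees with (Q2).
\end{proof}

By (H3), $\ld(A_X+A_Z)\le\ld(1+A_X+A_Z)\le\ld(1+A_X)+\ld(1+A_Z)$. Therefore
\begin{equation}\label{eq:triangle}
V(X,Z)\le V(X,Y)+V(Y,Z)+Cn.
\end{equation}
A round of simultaneous flips changes $X_T$ by a $3$-quasiconformal map, which is affine on each flipped rhombus. Such a map changes $\|\cdot\|^2$ by a factor at most $3$. So if $T'$ is obtained from $T$ by $h\ge1$ rounds, then
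\begin{equation}\label{eq:rounds}
V(T,T')\le Chn.
\end{equation}

Our real concern is the reverse of \eqref{eq:triangle}, for which we use the following criterion.

\begin{lemma}[Splitting implies additivity]\label{lem:criterion}
Let $N\ge n$ and $c\ge1$. Suppose that for each $s\in(0,n]$ there is a submodule of $\cH$ of codimension at most $s$, each element of which can be written as $w=w^++w^-$ with
\[
\|w^+\|_X+\|w^+\|_Y+\|w^-\|_Z\le(2N/s)^c\|w\|_Y.
\]
Then $V(X,Y)+V(Y,Z)\le V(X,Z)+Ccn\log(2N/n)$.
\end{lemma}

\begin{proof}
Let $D=\big((1+A_X)^{-1}+(1+A_Z)^{-1}\big)^{-1}$. Then
\[
\langle Dw,w\rangle_Y=\min_{w=w^++w^-}\big(\|w^+\|_X^2+\|w^+\|_Y^2+\|w^-\|_Y^2+\|w^-\|_Z^2\big).
\]
The hypothesis and (H2) give $\ld(1+2D)\le Ccn\log(2N/n)$. Since $D^{-1}$ is the product $(1+A_X)^{-1}(2+A_X+A_Z)(1+A_Z)^{-1}$,
\[
\ld(1+A_X)+\ld(1+A_Z)=\ld(A_X+A_Z)+\ld\big(1+2(A_X+A_Z)^{-1}\big)+\ld D.
\]
By \eqref{eq:dual}, $(A_X+A_Z)^{-1}=J^{-1}(A_X^{-1}+A_Z^{-1})^{-1}J\le J^{-1}DJ$. So each of the last two terms is at most $\ld(1+2D)$, and Lemma~\ref{lem:det} finishes the proof.
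\end{proof}

\section{A uniform splitting at each section}\label{sec:split}

In this section we verify the hypothesis of Lemma~\ref{lem:criterion}. Fix sections $T_-\le T\le T_+$ and set
\[
X=X_{T_-},\quad Y=X_T,\quad Z=X_{T_+},\quad B=B(X,Z),\quad N=\vol(B)+n.
\]
The letters $\cE$ and the maps $\eta^\pm$ are those of the middle section $T$.

\begin{proposition}[Splitting]\label{prop:split}
For each $s\in(0,n]$ there is a submodule of $\cH$ of codimension at most $s$, each element of which can be written as $w=w^++w^-$ with
\[
\|w^+\|_X+\|w^+\|_Y+\|w^-\|_Z\le(2N/s)^C\|w\|_Y.
\]
\end{proposition}

The plan is to represent $w$ by weights on the letters and pair the weights with $\eta^\pm$. This splits $w$ into two forms that are not closed. We then correct them to closed forms using the hyperbolic geometry of $B$.

\subsection{Two lemmas on primitives}

\begin{lemma}[Weights on letters]\label{lem:weights}
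For $s\in(0,n]$ there are a submodule $\cH_s\subset\cH$ of codimension at most $s$ and an operator $\cH_s\to\ell^2(\cE)$, $w\mapsto a$, with $\|a\|\le C(n/s)^2\|w\|_Y$ and the following property. The cochain $a$ is the coboundary of a function $u$ on the vertices of $\Gamma$, and on $\cV$ this function differs by an $\ell^2$ function from a primitive of the $Y$-harmonic form representing $w$.
\end{lemma}

\begin{proof}
Consider first a graph of valence at most $2$ on which $G$ acts freely, with $m$ orbits of edges. Its components are paths, cycles and lines. On these, $dd^*$ is diagonalized by Fourier series, and the proportion of its spectrum in $(0,\lambda^2]$ is at most $\lambda$. So among the $\ell^2$ one-cochains that sum to zero on cycles there is a submodule of codimension at most $\lambda m$ on which $d$ has an equivariant right inverse of norm at most $1/\lambda$. We use this twice, with $\lambda=s/Cn$.

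Let $u_0$ be a primitive of the harmonic form, and let $b$ be the coboundary of $u_0$ on the graph of spokes. In the equilateral metric the spokes stay a definite distance from the vertices. So the interior gradient estimate for harmonic functions gives $\|b\|\le C\|w\|_Y$.

The neutral spokes form a graph of valence at most $2$. After passing to a submodule, we can therefore subtract from $u_0$ a function of $\ell^2$ norm at most $\|b\|/\lambda$ to get a function $u$, on centers and midpoints, that is constant along neutral spokes. Next take the disjoint union, over $v\in\cV$, of the cycles of spokes that surround $v$. Each spoke occurs twice in it. After passing to a further submodule, we get constants $u(v)$ such that the differences $u-u(v)$ on these cycles have total $\ell^2$ norm at most $C\|b\|/\lambda^2$. This bounds the coboundary of $u$ on the corner arcs. Finally, $u-u_0$ is $\ell^2$ on the centers, and both $u$ and $u_0$ have $\ell^2$ coboundary on the corner arcs. So $u-u_0$ is $\ell^2$ on $\cV$.
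\end{proof}

Let $\cZ$ be the $L^2$ closure of the space of square integrable $2$-forms on $\wt B$ that are restrictions of smooth closed forms on $\HH^3$.

\begin{lemma}[Primitives on a block]\label{lem:primitive}
For $s\in(0,n]$ there is an operator $\xi\mapsto\beta$, from a submodule of $\cZ$ of codimension at most $Cs$ to $1$-forms of Sobolev class $W^{1,2}$ on $\HH^3$, such that $d\beta=\xi$ on $\wt B$ and
\[
\|\beta\|_{L^2(\wt B)}+\|\beta\|_{L^2(\partial\wt B)}\le C(N/s)\|\xi\|.
\]
\end{lemma}

\begin{proof}
In the coordinates of (Q1), define a Lipschitz map $\Psi\colon\HH^3\to\wt B$ to be the identity on $\wt B$, and to send $(x,\rho)$ to $(x,\frac12(1+e^{1-\rho}))$ for $\rho\ge1$. Outside $\wt B$ it is injective and scales all directions by $e^{-\rho}$, up to a universal factor. So $\Psi^*$ is an operator of norm at most $C$ from $\cZ$ to closed $L^2$ forms on $\HH^3$.

Set $\lambda=s/N\le1$, and let $E$ be the spectral projection for $[0,\lambda^2]$ of the Laplacian $\Delta$ on $2$-forms of $\HH^3$. The pointwise trace of $e^{-t\Delta}$ is $O(t^{-1/2})$ for $t\ge1$ \cite{Lo}. Since $E\le e\cdot e^{-\Delta/\lambda^2}$, the pointwise trace of $E$ is at most $C\lambda$. So the operator $A\xi=(E\Psi^*\xi)|_{\wt B}$ on $\cZ$ satisfies $\|A\|_2^2\le C\lambda\vol(B)\le Cs$.

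Put $\beta_0(\xi)=d^*\Delta^{-1}(1-E)\Psi^*\xi$. This form is coclosed, has $L^2$ norm at most $C\|\xi\|/\lambda$, and has differential $(1-E)\Psi^*\xi$. By the Bochner formula its $W^{1,2}$ norm is also at most $C\|\xi\|/\lambda$. On $\wt B$ its differential is $(1-A)\xi$.

By (H1) there is a submodule $\cZ_1$ of codimension at most $Cs$ on which $\|A\|\le1/2$. Let $A_1$ be $A$ precomposed with the orthogonal projection to $\cZ_1$. Then $1-A_1$ is invertible, with inverse of norm at most $2$, so $(1-A_1)\cZ_1$ also has codimension at most $Cs$. For $\xi$ in this submodule take $\beta=\beta_0((1-A_1)^{-1}\xi)$. The boundary estimate follows from the $W^{1,2}$ estimate by integrating along the normal segments $1\le\rho\le2$, using (Q1).
\end{proof}

\subsection{From cochains to forms}
Attach collars $X\times[0,1]$ and $Z\times[0,1]$ to $B$ along the level $t=1$, and call the result $W$. Its boundary is $X\sqcup Z$. We define an equivariant Lipschitz partition of unity $(P_v)_{v\in\cV}$ on $\wt W$, with compact supports, as follows.

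On $\HH^3$, convolve the indicator functions of the translates of a Dirichlet domain with a fixed smooth radial bump of integral one. Index the results equivariantly by one orbit in $\cV$, and set the other $P_v$ to zero. Then $\sum_v|dP_v|\le C$. We use these functions on $\wt B$.

On $\wt X$, let $b_v$ be the barycentric coordinates of $\wt T_-$, and let $P_v$ be proportional to $\max(b_v-\frac14,0)$. These functions are constant near the vertices and uniformly Lipschitz in the equilateral metric. Do the same on $\wt Z$, using $\wt T_+$. Let $g=1+\sum_v|dP_v|$ on $X\sqcup Z$, measured in the Poincar\'e metric. By conformal invariance of the energy, $\int g^2\le Cn$.

On the collars interpolate linearly in $t$. There $\sum_v|\partial_tP_v|\le2$, and the derivatives along the surface sum to at most $Cg$.

For a function $f$ on $\cV^{j+1}$, define the form
\[
I(f)=\sum f(v_0,\dots,v_j)\,P_{v_0}\,dP_{v_1}\wedge\dots\wedge dP_{v_j}.
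\]
Since $\sum P_v=1$, we have $dI(f)=I(\delta f)$. For a letter $p$, let $\eta_p^\pm$ be the coefficient of $p$ in $\eta^\pm$, and let $\alpha_p^\pm=I(\eta_p^\pm)$. These forms have compact support, because only finitely many orbits of pairs $(v_0,v_1)$ contribute. Write $\iota_t$ for contraction with $\partial_t$. By parts (2) and (3) of Proposition~\ref{prop:quasi},
\begin{equation}\label{eq:pointwise}
\begin{aligned}
&\textstyle\sum_p|d\alpha_p^\pm|\le C\ \text{ on }\wt B,
&\qquad&\textstyle\sum_p|\iota_td\alpha_p^\pm|\le Cg\ \text{ on the collars},\\
&\alpha_p^+=0\ \text{ on }\wt X,
&&\textstyle\sum_p|\alpha_p^-|\le Cg\ \text{ on }\wt Z.
\end{aligned}
\end{equation}
For $a\in\ell^2(\cE)$ set $\alpha^\pm=\sum_pa_p\alpha_p^\pm$. These are $L^2$ forms on $\wt W$ and on its boundary, by cocompactness. By \eqref{eq:pointwise}, each of the operators
\begin{equation}\label{eq:HS}
a\mapsto d\alpha^\pm|_{\wt B},\qquad a\mapsto\iota_td\alpha^\pm|_{\text{collars}},\qquad a\mapsto\alpha^-|_{\wt Z}
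\end{equation}
has $\|\cdot\|_2^2\le CN$.

\subsection{Constructing the splitting}
Fix $s\in(0,n]$. Call a quantity depending on $w$ \define{controlled} if it is given by an operator of norm at most $(2N/s)^C$ on a submodule of $(\cH,\|\cdot\|_Y)$ of codimension at most $Cs$. By (H1), a sum of two controlled quantities is controlled. So is the image of a controlled quantity under an operator with $\|\cdot\|_2^2\le CN$ or $\|\cdot\|_1\le CN$. We will use these rules a bounded number of times. As $s$ can be replaced by $s/C$ at the end, it suffices to find a splitting for which the three norms in Proposition~\ref{prop:split} are controlled.

Let $a$ and $u$ be given by Lemma~\ref{lem:weights}, so that $a$ is controlled. By Proposition~\ref{prop:quasi}(1),
\[
\alpha^++\alpha^-=I(\delta u)=d\Big(\sum_vu(v)P_v\Big).
\]
This form represents $w$ on both $\wt X$ and $\wt Z$. Indeed, on each of them $\sum u(v)P_v$ differs from a primitive of the harmonic form by a $W^{1,2}$ function.

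By \eqref{eq:HS}, $d\alpha^+|_{\wt B}$ is controlled. Lemma~\ref{lem:primitive} gives a form $\beta$ with $d\beta=d\alpha^+$ on $\wt B$, controlled in $L^2$ on $\wt B$ and on $\partial\wt B$. Let $\beta_1$ be its restriction to $\partial\wt B$. Extend $\beta$ over the collars, with no $dt$ term, by
\[
\beta_t=\beta_1-\int_t^1\iota_td\alpha^+.
\]
Then $d\beta=d\alpha^+$ on all of $\wt W$. By \eqref{eq:HS}, $\beta$ is controlled in $L^2$ on $\wt W$, on $\wt X$ and on $\wt Z$.

The form $\theta=\alpha^+-\beta$ is closed and square integrable. A primitive of it is locally $W^{2,2}$ on $\wt B$, and on a collar it is the sum of its value at $t=1$ and a locally Lipschitz function. This regularity suffices for Stokes' theorem below. Since $W$ is a product, the restrictions of $\theta$ to $\wt X$ and $\wt Z$ define the same class in $\cH$. Call it $w^+$, and set $w^-=w-w^+$.

On $\wt X$ we have $\theta=-\beta$, so $\|w^+\|_X$ is controlled. On $\wt Z$ the class $w^-$ is represented by $\alpha^-+\beta$, so $\|w^-\|_Z$ is controlled.

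\subsection{Finishing the proof}
It remains to control $\|w^+\|_Y$. We have no copy of $Y$ inside $W$, so we argue by duality. Set
\[
c_p=\int_{\wt X}\theta\wedge\alpha_p^-.
\]
After losing codimension $s$, we may assume that $J_Yw^+\in\cH_s$. Let $a'$ be the weights that Lemma~\ref{lem:weights} assigns to it. Since $\alpha_p^+=0$ on $\wt X$, the form $\sum_pa'_p\alpha_p^-$ represents $J_Yw^+$ there. Hence
\[
\|w^+\|_Y^2=\omega(w^+,J_Yw^+)=\sum_pa'_pc_p\le C(n/s)^2\|w^+\|_Y\|c\|.
\]
So Proposition~\ref{prop:split} follows from the next lemma.

\begin{lemma}
The vector $c\in\ell^2(\cE)$ is controlled.
\end{lemma}

\begin{proof}
For each letter $p$ choose, equivariantly, a vertex $o_p$ of the triangle of $\wt T$ that contains $p$. Write $a^+=\sum_{p'}a_{p'}\eta^+_{p'}$, and put
\[
h_p=I\big(a^+(o_p,\cdot)\big),\qquad\gamma_p=I\big(\delta a^+(o_p,\cdot,\cdot)\big)=\alpha^+-dh_p.
\]
Then $\theta=dh_p+(\gamma_p-\beta)$, and $\gamma_p-\beta$ is closed. Apply Stokes' theorem on $\wt X$ to the first summand and on $\wt W$ to the second. With signs that depend only on orientations, we get
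\begin{equation}\label{eq:stokes}
c_p=-\int_{\wt X}h_p\,d\alpha_p^-\ \pm\int_{\wt Z}(\gamma_p-\beta)\wedge\alpha_p^-\ \pm\int_{\wt W}(\gamma_p-\beta)\wedge d\alpha_p^-.
\end{equation}

Consider the terms containing $\beta$. On the collars $\beta$ has no $dt$ term, so it pairs only with $\iota_td\alpha_p^-$. Up to Hodge stars, these terms are therefore obtained by applying the adjoints of the operators \eqref{eq:HS} to $\beta$. So they are controlled.

Each of the other three terms has the form $\sum_{p'}m_{pp'}a_{p'}$ for a $G$-invariant matrix $m$ with finitely many orbits of nonzero entries. Writing $m$ as a sum over these orbits shows that
\[
\|m\|_1\le\sum_{p\in\cE/G}\ \sum_{p'\in\cE}|m_{pp'}|.
\]
It suffices to bound this by $CN$. After unfolding, it is at most the integral over $W$, $Z$ or $X$ of the sum, over all $p$ and $p'$, of the absolute values of the integrands.

Consider the terms containing $\gamma_p$. By Proposition~\ref{prop:quasi}(2), $|\delta\eta^+(o_p,\cdot,\cdot)|\le C$ wherever $o_p$ lies. Also $|\delta\eta^-|\le C$, and $|\eta^-|\le C$ on the edges of $\wt T_+$. So the sum is at most $C$ on $B$, and at most $Cg^2$ on $Z$. It is also at most $Cg^2$ on the collars, since one of the three derivatives in a $3$-form is $\partial_t$. The total is at most $CN$.

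Finally consider the term containing $h_p$, at a point of a triangle $xyz$ of $\wt T_-$. There $\sum_p|d\alpha_p^-|\le Cg^2$. A letter $p$ contributes only if it occurs in $\delta\eta^-(x,y,z)$, which equals $\delta(\eta^++\eta^-)(x,y,z)$. By Proposition~\ref{prop:quasi}(4), $o_p$ is then equal to one of $x,y,z$, or joined to one of them by an edge of $\wt T$. Now $\eta^+$ vanishes on the edges of both $\wt T$ and $\wt T_-$. So Proposition~\ref{prop:quasi}(2) gives $|\eta^+(o_p,v)|\le C$ for $v=x,y,z$. The sum is again at most $Cg^2$, and its integral is at most $Cn$.
\end{proof}

\section{Additivity of volume}\label{sec:add}

Proposition~\ref{prop:split} and Lemma~\ref{lem:criterion} together show that any sections $T_-\le T\le T_+$ satisfy
\begin{equation}\label{eq:reverse}
V(T_-,T)+V(T,T_+)\le V(T_-,T_+)+Cn\log\big(2+V(T_-,T_+)/n\big).
\end{equation}
We now iterate this, merging blocks in pairs so that the errors are summable.

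\begin{proof}[Proof of Theorem~\ref{th:add}]
By \eqref{eq:triangle}, $V(T_0,T_k)\le\Sigma+Ckn$. For the opposite bound, remove the intermediate sections in stages. At stage $j\ge0$ remove those $T_i$, with $0<i<k$, for which $i$ is an odd multiple of $2^j$. There are at most $k/2^j$ of them. Each removal merges two blocks, and by \eqref{eq:triangle} the merged blocks of one stage have total volume at most $\Sigma+Ckn$. The logarithm is concave, and $x\log(2+y/x)$ is increasing in $x$. So by \eqref{eq:reverse}, stage $j$ lowers the sum of the volumes by at most
\[
C\,\frac{kn}{2^j}\log\Big(2+2^j\,\frac{\Sigma+Ckn}{kn}\Big).
\]
The sum over $j$ is at most $Ckn\log(2+\Sigma/kn)$. This proves the first statement.

Given a chain, extend it by $T_{i+k}=\phi^{-1}(T_i)$ and apply the first statement to $T_0,\dots,T_{2mk}$. Divide by $2m$, let $m\to\infty$, and use (Q3).
\end{proof}

For a chain, the theorem implies
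\begin{equation}\label{eq:compare}
\Sigma\le2\vol(M)+Ckn.
\end{equation}
So $\Sigma$ can be replaced by $\vol(M)$ inside the logarithm.

\section{The uniform model}\label{sec:model}

In this section we prove the following quantitative form of Theorem~\ref{th:model}.

\begin{theorem}[Model for an arbitrary chain]\label{th:quant}
Let $\cM$ be the model of a chain $T_0\le\dots\le T_k$ for $M$, and put
\[
\mathsf E=kn\log\big(2+\vol(M)/kn\big).
\]
There is a homotopy equivalence $F\colon\cM\to M$ with the following property. For all $\ep,R>0$ there is an open subset $U$ of the blocks on which $F$ is a smooth embedding with $(1+\ep)$-bilipschitz derivative, and
\[
\vol(\cM\smallsetminus U_R)+\vol(M\smallsetminus F(U_R))\le C(\ep,R)\,\mathsf E.
\]
\end{theorem}

\subsection{The natural map}
The model $\cM$ is homeomorphic to the mapping torus of $\phi$, so we may identify $\pi_1(\cM)$ with $\pi_1(M)$ and orient $\cM$ accordingly. The next lemma is the construction of \cite{BCG}, carried out so that it extends across the collars.

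\begin{lemma}\label{lem:natural}
There is a Lipschitz homotopy equivalence $F\colon\cM\to M$ of degree one, smooth on the blocks, such that:
\begin{enumerate}
\item $|\Jac F|\le1$ on the blocks and $|\Jac F|\le C$ on the collars;
\item for each $\ep>0$ there is $\delta\in(0,0.1)$, depending only on $\ep$, such that $dF$ is $(1+\ep)$-bilipschitz at points of the blocks where $\Jac F\ge1-\delta$;
\item $|d\Jac F|\le C$ at points of the blocks where $\Jac F\ge0.9$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the chain periodically, and let $\Xi=\bigsqcup_{i\in\mathbb Z}\wt X_{T_i}$, with hyperbolic area as its measure. The group $\pi_1(M)$ acts freely and properly on $\Xi$. Fix an equivariant Borel map $f_0\colon\Xi\to\wt M=\HH^3$.

For $y$ in a lifted block $\wt B(T_{i-1},T_i)$, the visual measure of $y$ is carried by the two domains of discontinuity. So it is a probability measure on $\Xi$, whose density we write as $\varphi_y^2$ with $\varphi_y\ge0$. The function $-\log\varphi_y(\xi)$ is a Busemann function of $y$. Hence $\|d\varphi(v)\|_{L^2}^2=|v|^2/3$ for each tangent vector $v$ at $y$. At a point $(x,t)$ of a collar put
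\[
\varphi_{(x,t)}^2=\cos^2(\pi t/2)\,\varphi_{(x,0)}^2+\sin^2(\pi t/2)\,\varphi_{(x,1)}^2.
\]
By (Q1), $\|d\varphi(v)\|_{L^2}\le C|v|$ there.

Let $\nu_z$ be the visual measure of $z\in\wt M$, and set $\sigma_y=\int_\Xi\nu_{f_0(\xi)}\varphi_y(\xi)^2\,d\xi$. This probability measure on $\partial\wt M$ has full support and no atoms. Let $F(y)$ be its barycenter. That is, $F(y)$ is the unique point $z$ with $\int db_\zeta|_z\,d\sigma_y(\zeta)=0$, where $b_\zeta$ is a Busemann function at $\zeta$. The map $F$ is equivariant, and by the implicit function theorem it has the stated regularity. So it descends to a homotopy equivalence of degree one.

Let $H=\int db_\zeta\otimes db_\zeta\,d\sigma_y$, evaluated at $F(y)$. It is positive definite with trace $1$. Differentiate the defining equation, using that the Hessian of $b_\zeta$ is $1-db_\zeta\otimes db_\zeta$. The Cauchy--Schwarz inequality gives
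\[
|\langle(1-H)dF(v),v'\rangle|\le2\langle Hv',v'\rangle^{1/2}\|d\varphi(v)\|_{L^2}.
\]
So $dF=\frac2{\sqrt3}(1-H)^{-1}H^{1/2}A$, where $\|A\|\le1$ on the blocks and $\|A\|\le C$ on the collars. If $H$ has eigenvalues $a,b,c$, then $\Jac F=j(H)\det A$, with
\[
j(H)=\Big(\frac43\Big)^{3/2}\frac{\sqrt{abc}}{(a+b)(b+c)(c+a)}.
\]
Since $a+b+c=1$, the denominator is at least $\frac89(ab+bc+ca)\ge\frac89\sqrt{3abc}$. Thus $j\le1$, with equality only when $H=\frac13$. This proves (1).

If exactly one eigenvalue tends to $0$ then $j\to0$. If two do, then $\limsup j\le\frac12(\frac43)^{3/2}<0.8$. So $\{j\ge0.9\}$ is a compact set of positive definite matrices. It follows that as $\Jac F\to1$ on a block, $H$ tends to $\frac13$ and the singular values of $A$ tend to $1$. This proves (2).

On the same compact set $(1-H)^{-1}$ is bounded. On a block, the first and second derivatives of the defining equation in $y$ and $z$ are universally bounded, because the derivatives of Busemann functions are. So the first and second derivatives of $F$ are bounded where $\Jac F\ge0.9$. This proves (3).
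\end{proof}

\subsection{Removing the bad set}
Write $N_r(A)$ for the $r$-neighborhood of a subset $A$ of a complete hyperbolic $3$-manifold, and $\upsilon(r)$ for the volume of a ball of radius $r$ in $\HH^3$. Then
\begin{equation}\label{eq:nbhd}
\vol N_{R}(A)\le\frac{\upsilon(R+r)}{\upsilon(r)}\vol N_r(A).
\end{equation}
Indeed, the $(R+r)$-ball about any lift of a point of $N_R(A)$ contains an $r$-ball lying over $N_r(A)$, and the inequality follows from Fubini's theorem.

\begin{proof}[Proof of Theorem~\ref{th:quant}]
Let $\cB$ be the union of the blocks, and take $F$ from Lemma~\ref{lem:natural}. We have $\int_{\cM}\Jac F=\vol(M)$, and the collars have volume $2\pi kn$. By Theorem~\ref{th:add} and \eqref{eq:compare}, $\vol(\cB)\le\vol(M)+C\mathsf E$. Together with Lemma~\ref{lem:natural}(1) and the area formula, this gives
\begin{equation}\label{eq:defect}
\int_{\cB}(1-\Jac F)\le C\mathsf E,\qquad\int_M\big(\#F^{-1}(z)-1\big)\,dz\le C\mathsf E.
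\end{equation}
Both integrands are nonnegative. Assume $\ep\le1$ and take $\delta$ from Lemma~\ref{lem:natural}(2). We define three bad sets. Their neighborhoods are taken in the disjoint union of the quasi-Fuchsian manifolds containing the blocks.

Let $A_1=\partial\cB$. By (Q1), $\vol N_1(A_1)\le Ckn$.

Let $A_2$ be the set of points of $\cB$, at distance at least $1$ from $A_1$, where $\Jac F<1-\delta$. By Lemma~\ref{lem:natural}(3) we have $\Jac F\le1-\delta/2$ on $N_{\delta/C}(A_2)$. By \eqref{eq:defect}, this neighborhood has volume at most $C\mathsf E/\delta$.

Let $U_0$ be the set of points of $\cB$ at distance more than $3$ from $A_1\cup A_2$. Then $dF$ is $(1+\ep)$-bilipschitz on $N_2(U_0)$. Let $A_3$ be the set of $x\in U_0$ such that $F(x)=F(x')$ for some other $x'\in U_0$. A path of length at most $1/4$ from such an $x$ maps to a path of length at most $1/2$. This path also lifts under $F$ starting at $x'$, and by uniqueness of lifts the two lifts end at different points. So every point of $F(N_{1/4}(A_3))$ has at least two preimages. As $\Jac F\ge0.9$ on $N_{1/4}(A_3)$, the area formula and \eqref{eq:defect} give $\vol N_{1/4}(A_3)\le C\mathsf E$.

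Let $U=U_0\smallsetminus\overline{A_3}$. Then $F|_U$ is an embedding with $(1+\ep)$-bilipschitz derivative. The set $\cB\smallsetminus U_R$ lies in $N_{R+4}(A_1\cup A_2\cup A_3)$. So \eqref{eq:nbhd} gives $\vol(\cM\smallsetminus U_R)\le C(\ep,R)\mathsf E$. Finally,
\[
\vol(M\smallsetminus F(U_R))=\int_{\cM\smallsetminus U_R}\Jac F\le C\vol(\cM\smallsetminus U_R).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:model}]
Fix a large number $K_0$. Join a section $T_0$ to $\phi^{-1}(T_0)\ge T_0$ by single upward flips. Let $T_{i+1}$ be the first section after $T_i$ in this sequence with $V(T_i,T_{i+1})\ge K_0n$, or $\phi^{-1}(T_0)$ if there is none. By \eqref{eq:triangle} and \eqref{eq:rounds}, every block has volume at most $Kn$, where $K=K_0+C$.

If $k=1$, then $\vol(M)/kn\ge K$ by hypothesis. If $k\ge2$, then $\Sigma\ge kK_0n/2$, and \eqref{eq:compare} gives $\vol(M)/kn\ge K_0/4-C$. In both cases $\mathsf E/\vol(M)\le C\log K_0/K_0$. Moreover $|\vol(\cM)-\vol(M)|\le C\mathsf E$. So Theorem~\ref{th:quant} gives the result once $K_0$ is large in terms of $\ep$ and $R$.
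\end{proof}

\section{Locality of volume}\label{sec:local}

We finish by proving Theorem~\ref{th:local}. Given a sweep $(T_j)$, form a graph whose vertices are the pairs $(\sigma,j)$, where $\sigma$ is an edge or a triangle of $\wt T_j$. Join each triangle to its three sides, and record their cyclic order. Draw an arrow from $(e,j)$ to $(e',j+1)$ if $e'=e$ or $e'$ replaces $e$, and record which case occurs. The \define{$r$-pattern} $\pi_r(e,j)$ is the isomorphism type of the decorated rooted ball of radius $r$ about a lift of $(e,j)$. The graph has valence at most $4$, so there are finitely many $r$-patterns.

We first replace the determinant of Lemma~\ref{lem:det} by a combinatorial one. Let $d_0$ and $d_1$ be the coboundary maps on the $\ell^2$ cochains of $\wt T_j$, and let $\Pi_j$ be the orthogonal projection to $\ker d_0^*\cap\ker d_1\cong\cH$. A round of flips acts on $1$-cochains by giving each new diagonal the average of the sums along the two boundary paths joining its ends. This map has norm at most $\sqrt3$ and induces the identity on $\cH$. Fix $h\ge1$, let $\Phi_j$ be the composition of these maps from $T_j$ to $T_{j+h}$, and set $D_j=\Pi_{j+h}\Phi_j\Pi_j$.

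\begin{lemma}\label{lem:comb}
$V(T_j,T_{j+h})=3\pi\tr\log(1+D_j^*D_j)+O(n)$.
\end{lemma}

\begin{proof}
For a section $T$, let $\|w\|_T$ be the least norm of an $\ell^2$ cocycle on $\wt T$ representing $w$. Let $A_T$ be the corresponding positive operator on $\cH$. Linear interpolation over equilateral triangles shows that $A_{X_T}\le A_T$. Each edge is homotopic to a path of two corner arcs. So Lemma~\ref{lem:weights} gives $\|w\|_T\le C(n/s)^2\|w\|_{X_T}$ on a submodule of codimension at most $s$. By (H2) and \eqref{eq:dual}, $0\le\ld A_T\le Cn$.

Write $T=T_j$ and $T'=T_{j+h}$. Two applications of the last part of (H3) give
\[
0\le\ld(A_T+A_{T'})-\ld(A_{X_T}+A_{X_{T'}})\le\ld A_T+\ld A_{T'}\le Cn.
\]
Since $\tr\log(1+D_j^*D_j)=\ld(A_T+A_{T'})-\ld A_T$, the claim follows from Lemma~\ref{lem:det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
The sections $T_j,T_{j+h},\dots,T_{j+Lh}$ form a chain for the mapping torus of $\phi^h$. Apply Theorem~\ref{th:add} and \eqref{eq:rounds} to it, and average over $j=1,\dots,L$. This gives
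\begin{equation}\label{eq:average}
\Big|h\vol(M)-\sum_{j=1}^LV(T_j,T_{j+h})\Big|\le CLn\log(2+h).
\end{equation}

Next we approximate $\Pi_j$ by a local operator. For an integer $m$, let $\mathbf 1_m$ be the projection to the vertices of valence at most $m$, and put $\Delta_m=d_1^*d_1+d_0\mathbf 1_md_0^*$. This is a matrix over $\mathbb ZG$ of size at most $9n$ and norm at most $2m+6$. At most $18n/m$ vertices of $T_j$ have valence greater than $m$. So $\ker\Delta_m$ contains the image of $\Pi_j$ with codimension at most $18n/m$. Since $G$ is residually finite, L\"uck's estimate \cite{Lu1} shows that for $\lambda<1$ the spectral projection of $\Delta_m$ for $(0,\lambda]$ has trace at most $Cn\log(2m+6)/|\log\lambda|$. Given $\delta>0$, we can therefore choose $m$ and then $l$, depending only on $\delta$, so that
\[
\wh\Pi_j=\Big(1-\frac{\Delta_m}{2m+6}\Big)^l\qquad\text{satisfies}\qquad0\le\wh\Pi_j\le1,\quad\|\wh\Pi_j-\Pi_j\|_1\le\delta n.
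\]

Choose a polynomial $f$ with $|f(x)-\log(1+x)|\le1$ on $[0,3^h]$, and set $\wh D_j=\wh\Pi_{j+h}\Phi_j\wh\Pi_j$. If $\delta$ is small enough in terms of $h$ and $f$, then Lemma~\ref{lem:comb} gives
\[
V(T_j,T_{j+h})=3\pi\tr f(\wh D_j^*\wh D_j)+O(n).
\]
This trace is a sum of diagonal matrix entries, one for each edge $e$ of $T_j$. The operator $\Delta_m$ only couples edges that share a triangle or a vertex of valence at most $m$. So each diagonal entry is determined by $\pi_r(e,j)$, for some $r$ depending only on $h$. Let $\psi(\pi_r(e,j))$ be $3\pi/h$ times this entry. By \eqref{eq:average}, the error in Theorem~\ref{th:local} is at most $CLn\log(2+h)/h$. This is less than $\ep Ln$ when $h$ is large in terms of $\ep$.
\end{proof}

\end{document}
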